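# A Lindström theorem for interpolation between $L_{\kappa^+\omega}$ and $L_{\kappa^+\kappa}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\kappa$ be a singular strong limit cardinal of countable cofinality. Neither $L_{\kappa^+\omega}$ nor $L_{\kappa^+\kappa}$ has Craig interpolation, but valid implications of the first have interpolants in the second. An old problem, recorded by Shelah, asks whether some logic between the two has interpolation.

We prove in ZFC that there is exactly one such logic, up to expressive equivalence. It consists of the sentences of $L_{\kappa^+\kappa}$ whose truth value does not change when the quantifiers are restricted to tuples bounded in an $\omega$-chain of subsets. The proofs adapt the coding of partial isomorphisms behind Lindström's theorem. Assuming an $\omega_1$-Erdős cardinal, we also give a negative answer to a question of Shelah on the upward Löwenheim–Skolem property.

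## 1. Introduction

When a logic lacks Craig interpolation, the missing interpolants can often be found in a stronger logic. Usually the stronger logic lacks interpolation too, and one would like to know whether some logic in between contains all of its own interpolants. For infinitary languages, the model result is the following.

**The countable interpolation theorem [9].** *The logic $L_{\omega_1\omega}$ has interpolation.*

The larger logics $L_{\lambda\mu}$ do not [10]. At strong limit cardinals of countable cofinality, however, a relative version survives.

**The relative interpolation theorem [2, 7].** *If $\kappa$ is a strong limit cardinal of cofinality $\omega$, then every valid implication of $L_{\kappa^+\omega}$ has an interpolant in $L_{\kappa^+\kappa}$.*

Shelah lists the resulting question among the old problems of the subject.

**Problem [11, Problem 1.4].** *Let $\kappa$ be a singular strong limit cardinal of cofinality $\omega$. Is there a logic with interpolation between $L_{\kappa^+\omega}$ and $L_{\kappa^+\kappa}$?*

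Two earlier results come close. For $\kappa=\beth_\kappa$, Shelah [11] constructs a logic $L^1_\kappa$ with interpolation between $\bigcup_{\lambda<\kappa}L_{\lambda^+\omega}$ and $\bigcup_{\lambda<\kappa}L_{\lambda^+\lambda^+}$. It does not contain $L_{\kappa^+\omega}$. Džamonja and Väänänen [4] obtain a partial solution from Karp's chain logic [7] and Cunningham's interpolation theorem for it [3]. Their solution changes the class of models: a sentence is evaluated in a structure together with a decomposition into an $\omega$-chain, and its truth value may depend on the decomposition. They also single out the sentences for which it does not. To our knowledge, the problem for ordinary structures has remained open.

We show that these *chain-independent* sentences solve the problem, and that nothing else does.

**Main theorem.** *Let $\kappa$ be a singular strong limit cardinal of cofinality $\omega$. A logic between $L_{\kappa^+\omega}$ and $L_{\kappa^+\kappa}$ has interpolation if and only if it is equivalent to the chain-independent fragment of $L_{\kappa^+\kappa}$.*

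Our approach comes from the work of van Benthem, ten Cate and Väänänen [1] on fragments of first-order logic. Their key observation is that a weak logic can describe a back-and-forth system, once the partial isomorphisms are named by points and given an index. In a countable model of the description, the system produces an isomorphism. They use this to characterize fragments defined by an invariance property. Here $L_{\kappa^+\omega}$ plays the part of their three-variable fragment, and countable models are replaced by countable unions of named sets of size below $\kappa$.

We work from both ends of the interval. Section 2 cuts $L_{\kappa^+\kappa}$ down to its chain-independent fragment, and extracts interpolants from the failed attempts to build an isomorphism. Section 3 starts from an arbitrary logic with interpolation in the interval. We show that interpolation supplies the Löwenheim–Skolem property which the coding needs, and deduce uniqueness. The same tool gives a conditional answer to [11, Question 1.7]. Whether its large cardinal hypothesis can be removed is left open.

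## 2. From $L_{\kappa^+\kappa}$ downwards

In this part we define the chain-independent fragment and prove that it has interpolation.

### 2.1. The chain-independent fragment

Except in Section 3.3, $\kappa$ is an uncountable strong limit cardinal of cofinality $\omega$. A set is *small* if it has fewer than $\kappa$ elements. We fix infinite cardinals $\kappa_0<\kappa_1<\cdots$ with supremum $\kappa$ and $2^{\kappa_n}\le\kappa_{n+1}$.

Vocabularies are relational, nullary symbols are allowed, and structures are non-empty. Constants and functions in auxiliary sentences abbreviate their graphs. Formulas of $L_{\kappa^+\kappa}$ are built from atomic ones by negation, conjunctions of at most $\kappa$ formulas, and existential quantification over small sets of variables. Each formula has a small set of free variables and at most $\kappa$ subformulas. In $L_{\kappa^+\omega}$, these sets of variables are finite.

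An *intermediate logic* is a class $\mathcal L$ of sentences of $L_{\kappa^+\kappa}$ that contains $L_{\kappa^+\omega}$ and is closed under:

- negation and binary conjunction;
- renaming of relation symbols;
- relativisation $\varphi\mapsto\varphi^U$ to a unary predicate $U$.

These are the closure conditions of [1]. An abstract logic whose expressive power lies in our interval is identified with the class of $L_{\kappa^+\kappa}$-sentences equivalent to its sentences. Two logics are *equivalent* if they define the same classes of structures. We say that $\mathcal L$ has *interpolation* if, whenever $\varphi,\psi\in\mathcal L$ and $\varphi\models\psi$, there is a $\theta\in\mathcal L$ with $\varphi\models\theta\models\psi$ all of whose relation symbols occur in both $\varphi$ and $\psi$.

**Definition 2.1** (cf. [7, 4]). A *chain* on a structure $M$ is a sequence $C_0\subseteq C_1\subseteq\cdots$ of subsets with union $M$. We call $(M,C)$ a *chain model*. A set is *bounded* if it is contained in some $C_n$, and a map into $M$ is bounded if its range is. For bounded assignments $s$, the relation $(M,C)\models\varphi[s]$ is defined as usual, except that quantifiers range over bounded tuples only.

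A formula with finitely many free variables is *chain-independent* if, for every structure and assignment, its truth value is the same for all chains. We write $\mathrm{CI}_\kappa$ for the class of chain-independent sentences of $L_{\kappa^+\kappa}$.

The *trivial* chain $C_n=M$ gives the ordinary semantics. Thus a sentence of $\mathrm{CI}_\kappa$ holds in $(M,C)$ iff it holds in $M$. For example, "there are distinct $x_\alpha$ for $\alpha<\omega_1$" is chain-independent, because every chain on an uncountable set has an uncountable member. The sentence "there is an infinite descending sequence" is not.

**Proposition 2.2.** *$\mathrm{CI}_\kappa$ is an intermediate logic. Moreover, chain-independent formulas are closed under first-order quantification, under conjunctions of at most $\kappa$ formulas in a fixed finite set of free variables, and under substitution for relation symbols.*

*Proof.* Finite sets are bounded in every chain, so the connectives and first-order quantifiers have their usual meaning. This also gives $L_{\kappa^+\omega}\subseteq\mathrm{CI}_\kappa$. Closure under renaming is clear. Evaluating $\varphi^U$ in $(M,C)$ amounts to evaluating $\varphi$ in the substructure on $U$ with the chain $(C_n\cap U)_n$; if $U$ is empty, the chain plays no role. Finally, a chain-independent formula defines the same relation for every chain, which gives closure under substitution. ∎

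In particular, function symbols can be exchanged for their graphs, so the restriction to relational vocabularies is harmless.

### 2.2. Describing a chain model in $\omega$ steps

We approximate chain models by pieces, of which there are fewer than $\kappa$ kinds at each level. Recording actual witnesses would create too many kinds. We therefore record only a deadline by which a witness must appear. This device is modelled on the postponed obligations in Shelah's game [11].

Fix a sentence $\sigma\in L_{\kappa^+\kappa}$ and a vocabulary $\rho$ of size at most $\kappa$ containing its symbols. Let $\Phi$ consist of the subformulas of $\sigma$, the formula $z_0=z_1$, and a formula $Rz_0\dots z_{k-1}$ for each $R\in\rho$. Write $\Phi$ as an increasing union of sets $\Phi_n$ such that:

- $|\Phi_n|\le\kappa_n$, and $z_0=z_1$ belongs to $\Phi_0$;
- each member of $\Phi_n$ has at most $\kappa_n$ free variables, and so does $\chi$ whenever $\exists\bar y\,\chi\in\Phi_n$.

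An *$n$-query* is a pair $(\chi,e)$, where $\chi\in\Phi_n$ and $e$ maps the free variables of $\chi$ into $\kappa_n$. There are at most $2^{\kappa_n}$ of them, and each is also an $(n+1)$-query.

A *sample of level $n$* in a chain model $(M,C)$ is a bounded map $f:\kappa_n\to M$. An $n$-query $(\chi,e)$ is *true* for $f$ if $(M,C)\models\chi[f\circ e]$. Two kinds of query receive a *deadline*:

- for a false conjunction, the least $m$ such that some false conjunct lies in $\Phi_m$;
- for a true existential formula, the least $m$ such that it has witnesses in $C_m$.

The *description* of $f$ is the function that assigns to each $n$-query its truth value and, where applicable, its deadline.

We call $f$ *rich* if the following holds for every $m<n$. Whenever $(\exists\bar y\,\chi,e)$ is a true $m$-query with deadline at most $m$, the map $e$ extends to a map $e'$ from the free variables of $\chi$ into $\kappa_{m+1}$ with $(M,C)\models\chi[f\circ e']$. All samples of level $0$ are rich.

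A *$\sigma$-description* is the description of a rich sample in some chain model of $\sigma$. There are at most $2^{2^{\kappa_n}}<\kappa$ of level $n$.

**Lemma 2.3** (Extension). *Let $f$ be a rich sample of level $n$, and let $X$ be a bounded set of size at most $\kappa_{n+1}$. Then $f$ extends to a rich sample of level $n+1$ whose range contains $X$. The description of the new sample extends that of $f$.*

*Proof.* For each true existential $n$-query with deadline at most $n$, choose witnesses in $C_n$. Together with $X$ and $f(0)$, they form a non-empty bounded set of size at most $\kappa_{n+1}$. Extend $f$ by mapping $\kappa_{n+1}\setminus\kappa_n$ onto this set. ∎

**Lemma 2.4** (Limits). *Let $d$ be the union of an increasing sequence of $\sigma$-descriptions whose levels tend to infinity. Then there are a chain model $(N,D)$ of $\sigma$ and a surjection $g:\kappa\to N$ such that, for every query $(\chi,e)$,*
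$$(N,D)\models\chi[g\circ e]\quad\text{iff}\quad d\text{ declares }(\chi,e)\text{ true.}$$

*Proof.* The descriptions may come from different models. However, any finitely many queries are answered by a single description, hence according to a single sample in an actual chain model. We call this *local correctness*.

Put $\alpha\sim\beta$ if $d$ declares $z_0=z_1$ true of $(\alpha,\beta)$. By local correctness, $\sim$ is an equivalence relation, and it respects the atomic facts declared by $d$. These facts define a $\rho$-structure $N$ on $\kappa/{\sim}$. Let $g$ be the quotient map and let $D_n=g[\kappa_n]$. The bounded assignments are exactly the maps $g\circ e$ with the range of $e$ contained in some $\kappa_n$.

We prove the equivalence by induction on $\chi$. Local correctness handles atomic formulas and negations. It also shows that every conjunct of a conjunction declared true is declared true, and that every bounded instance of an existential formula declared false is declared false. Two cases remain.

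Suppose that a conjunction is declared false, with deadline $m$. Take a description in the sequence, of level at least $m$, that answers this query. By the meaning of the deadline, it declares some conjunct false.

Suppose that $(\exists\bar y\,\chi,e)$ is declared true. Choose $m$, at least its deadline, such that it is an $m$-query and $\chi\in\Phi_m$. Take a description in the sequence of level above $m$. It comes from a rich sample, so it declares $(\chi,e')$ true for some $e'\supseteq e$.

In both cases the induction hypothesis applies. Finally, $d$ declares $\sigma$ true, because all the descriptions come from chain models of $\sigma$. ∎

### 2.3. The interpolation theorem

The following lemma is the main step. Unlike in the interpolation theorem for chain logic [3], the isomorphism in its hypothesis need not respect the chains, and its conclusion concerns every chain.

**Lemma 2.5** (Separation). *Let $\sigma_0,\sigma_1\in L_{\kappa^+\kappa}$, in vocabularies of size at most $\kappa$ that both contain $\tau$. Suppose that no chain model of $\sigma_0$ has its $\tau$-reduct isomorphic to that of a chain model of $\sigma_1$. Then there is a $\tau$-sentence $\theta\in L_{\kappa^+\kappa}$ such that, for all structures $M$ and all chains $C,E$ on $M$:*

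1. *if $(M,C)\models\sigma_0$, then $(M,E)\models\theta$;*
2. *if $(M,C)\models\sigma_1$, then $(M,E)\models\neg\theta$.*

*Proof.* Apply Section 2.2 to both sentences. Let $\tau_k$ consist of the symbols of $\tau$ whose atomic formula lies in $\Phi_k$ on both sides. Then $\tau$ is the increasing union of the $\tau_k$. Take variables $v^i_\alpha$ for $i<2$ and $\alpha<\kappa$, and say that $v^i_\alpha$ *belongs to player $i$*.

Two players try to describe a chain model of $\sigma_0$, a chain model of $\sigma_1$, and an isomorphism between their $\tau$-reducts. In round $k=0,1,\dots$, player $i=k\bmod 2$ plays a quadruple $(d_k,V_k,t_k,h_k)$, where:

- $d_k$ is a $\sigma_i$-description of level $k$;
- $V_k$ is a set of variables with $V_{k-1}\subseteq V_k\subseteq V_{k-1}\cup\{v^i_\alpha:\alpha<\kappa_k\}$, where $V_{-1}=\emptyset$;
- $t_k$ is a satisfiable set of $\tau_k$-literals in the variables $V_k$ that decides every atomic $\tau_k$-formula in these variables, including equalities;
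- $h_k$ is a map from $V_k\cup\{v^i_\alpha:\alpha<\kappa_k\}$ to $\omega$.

The move is *legal* if:

(a) $d_k\supseteq d_{k-2}$, $h_k\supseteq h_{k-2}$ and $t_k\supseteq t_{k-1}$, whenever the earlier objects exist;

(b) every literal in $t_k$ whose variables all belong to player $i$ is true according to $d_k$, when $v^i_\alpha$ is read as $\alpha$;

(c) if $h_k(w)\le k$, then $w\in V_k$ and $t_k$ contains $w=v^i_\alpha$ for some $\alpha$.

A *position* is a finite sequence of legal moves. Each position admits fewer than $\kappa$ moves.

**Claim 1.** There is no infinite sequence of legal moves.

*Proof of claim.* Suppose there is one. Lemma 2.4 turns the descriptions of player $i$ into a chain model of $\sigma_i$, with underlying structure $N_i$ and surjection $g_i:\kappa\to N_i$. By (a) and (c), every variable enters some $V_k$. By first-order compactness, $\bigcup_k t_k$ is satisfied in a $\tau$-structure $B$, and we may assume that every element of $B$ is the value of a variable. By (b), sending $g_i(\alpha)$ to the value of $v^i_\alpha$ is a well-defined embedding of the $\tau$-reduct of $N_i$ into $B$. By (a) and (c), every variable is eventually equated with one belonging to player $i$, so this embedding is onto. Thus the two $\tau$-reducts are isomorphic, contrary to the hypothesis. ∎

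The tree of positions is therefore well-founded. For a position $p$ of length $k$, we define by recursion a formula $\theta_p$ with free variables in $V_{k-1}$:
$$\theta_p=\begin{cases}\bigvee_m\ \exists(V_k\setminus V_{k-1})\,\big(\bigwedge t_k\wedge\theta_{pm}\big)&\text{if $k$ is even,}\\[1mm] \bigwedge_m\ \forall(V_k\setminus V_{k-1})\,\big(\bigwedge t_k\to\theta_{pm}\big)&\text{if $k$ is odd.}\end{cases}$$
Here $m=(d_k,V_k,t_k,h_k)$ ranges over the legal moves at $p$. These are $\tau$-formulas of $L_{\kappa^+\kappa}$. Let $\theta$ be the sentence assigned to the empty position.

**Claim 2.** If $(M,C)\models\sigma_0$ and $E$ is any chain on $M$, then $(M,E)\models\theta$.

*Proof of claim.* Consider plays in which the variables receive values in $M$, in such a way that the assignment to each $V_k$ is $E$-bounded and satisfies $t_k$. We give a strategy for player $0$.

In round $k$, she chooses a rich sample $f_k$ of level $k$ in $(M,C)$. It extends $f_{k-2}$ if $k\ge2$, and its range contains all values of variables in $V_{k-1}$ that lie in $C_k$. This is possible by Lemma 2.3. She takes the value of $v^0_\alpha$ to be $f_k(\alpha)$ for $\alpha<\kappa_k$, and plays as follows:

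- $d_k$ is the description of $f_k$;
- $V_k=V_{k-1}\cup\{v^0_\alpha:\alpha<\kappa_k,\ f_k(\alpha)\in E_k\}$;
- $t_k$ is the set of $\tau_k$-literals true of the values of $V_k$;
- $h_k(w)$ is the least $j$ such that the value of $w$ lies in $C_j\cap E_j$.

The assignment to $V_k$ is $E$-bounded, and (a) and (b) hold. For (c), suppose that the value of $w$ lies in $C_k\cap E_k$. If $w$ belongs to player $0$, then $w\in V_k$, and the literal $w=w$ suffices. Otherwise $w\in V_{k-1}$. Its value is then $f_k(\alpha)$ for some $\alpha$, and $v^0_\alpha\in V_k$. So the move is legal.

By induction on the well-founded tree, $(M,E)\models\theta_p[s]$ for every position $p$ and assignment $s$ reached under this strategy. At even length, the strategy supplies a disjunct and its witnesses. At odd length, every legal move, with every $E$-bounded extension of $s$ satisfying $t_k$, is again consistent with the strategy. The empty position gives the claim. ∎

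This proves (1). The same strategy for player $1$, applied to the formulas $\neg\theta_p$, proves (2). ∎

The separating sentence need not be chain-independent. We repair this by iteration, as in the classical proof that disjoint invariant analytic sets are separated by an invariant Borel set (see [8, §14]).

**Theorem 2.6.** *$\mathrm{CI}_\kappa$ has interpolation.*

*Proof.* Let $\varphi\models\psi$ with $\varphi,\psi\in\mathrm{CI}_\kappa$, and let $\tau$ be their common vocabulary. Chain models of $\varphi$ and of $\neg\psi$ are ordinary models of these sentences. If two of them had isomorphic $\tau$-reducts, they would combine into a model of $\varphi\wedge\neg\psi$. So Lemma 2.5 applies to the pair $(\varphi,\neg\psi)$. Call the resulting sentence $\theta_0$.

Suppose that $\theta_n$ is a $\tau$-sentence that is false under every chain on every model of $\neg\psi$. Then Lemma 2.5 applies to $(\theta_n,\neg\psi)$. It gives a $\tau$-sentence $\theta_{n+1}$ with the same property, such that
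$$(M,C)\models\theta_n\quad\text{implies}\quad(M,E)\models\theta_{n+1}\qquad\text{for all }M,C,E.$$

Let $\theta=\bigvee_n\theta_n$. If $\theta$ holds under one chain on $M$, it holds under all of them, so $\theta\in\mathrm{CI}_\kappa$. Taking trivial chains, we get $\varphi\models\theta_0$, and $\theta_n\models\psi$ for all $n$. Hence $\theta$ is an interpolant. ∎

This answers the Problem. The solution lies strictly inside the interval. It expresses uncountability, which $L_{\kappa^+\omega}$ does not. By Lemmas 2.3 and 2.4, each of its satisfiable sentences has a model of size at most $\kappa$, whereas $L_{\kappa^+\kappa}$ can say that a linear order has cofinality above $\kappa$.

## 3. From $L_{\kappa^+\omega}$ upwards

We now show that there is no other solution. Lindström theorems normally assume a model existence property. For instance, Shelah's characterization of $L^1_\kappa$ assumes the existence of models that are countable unions of internal sets [11]. In our interval, a property of this kind follows from interpolation.

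### 3.1. Interpolation yields countable cofinality

A preorder is *$\lambda$-directed* if every subset of size below $\lambda$ has an upper bound, and *directed* if it is $\omega$-directed. We use a version of Henkin's inverse system with empty limit [5], made linear in the manner of Higman and Stone [6].

Let $P$ be a directed preorder. For $p\in P$, let $H(p)$ be the set of finite sequences from $P$ in which the last entry, and no other, is $\ge p$. For $p\le p'$, let $r_p:H(p')\to H(p)$ cut a sequence after its first entry that is $\ge p$. Then $r_p\circ r_{p'}=r_p$. Moreover, $r_p:H(p')\to H(p)$ is onto: if $s\in H(p)$, then either $s$ or $s^\frown p'$ lies in $H(p')$.

Regard the finite subsets of $H(p)$ as a vector space over the two-element field, and extend the maps $r_p$ linearly. They preserve the parity of the size of a set. Let $Y_0(p)$ and $Y_1(p)$ consist of the finite subsets of $H(p)$ of even and of odd size, respectively. A *thread* of $Y_i$ is a family of elements $w_p\in Y_i(p)$, for $p\in P$, with $r_p(w_{p'})=w_p$ whenever $p\le p'$.

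For a set $A\supseteq P$, let $\mathfrak Y_i(A,P)$ be the structure whose domain is the disjoint union of $A$ and $\{(p,y):p\in P,\ y\in Y_i(p)\}$. Its relations are $P$, $\le$, and two more:

- $J$ relates $(p,y)$ to $p$;
- $R$ relates $(p',y')$ to $(p,r_p(y'))$ for every $p\le p'$.

**Lemma 3.1.** *Let $P$ be a directed preorder.*

1. *$Y_0$ has a thread.*
2. *If $Y_1$ has a thread, then $P$ has a countable cofinal subset.*
3. *If $P$ is $\lambda$-directed, with $\lambda$ infinite, then $\mathfrak Y_0(A,P)$ and $\mathfrak Y_1(A,P)$ satisfy the same sentences of $L_{\infty\lambda}$.*

*Proof.* For (1), take $w_p=\emptyset$.

For (2), let $(w_p)$ be a thread of $Y_1$. Say that $q\in P$ *escapes* a sequence if no entry of the sequence is $\ge q$. We first show:

$(*)$ if $s\in w_p$ and $q$ escapes $s$, then some member of $w_q$ properly extends $s$.

Let $\ell$ be the linear functional that counts, modulo $2$, the sequences having $s$ as an initial segment. Choose $p'\ge p,q$. A sequence $u\in H(p')$ extends $s$ iff $r_p(u)=s$, so $\ell(w_{p'})=1$. Since $q$ escapes $s$, the sequence $u$ extends $s$ iff $r_q(u)$ does. Hence $\ell(w_q)=1$. As $s\notin H(q)$, this proves $(*)$.

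Suppose that $P$ has no countable cofinal subset. Then any countably many sequences are escaped by a single element. Every $w_p$ is non-empty, so $(*)$ gives sequences $s_0,s_1,\dots$ of strictly increasing length, each belonging to some $w_p$. Let $q$ escape all of them. By $(*)$, every $s_n$ is an initial segment of a member of the finite set $w_q$. This is impossible.

For (3), let $q\in P$ and $w\in Y_1(q)$. Let $f_{q,w}$ be the identity on $A$, and let it send $(p,y)$ to $(p,y+r_p(w))$ for $p\le q$. This is a partial isomorphism from $\mathfrak Y_0(A,P)$ to $\mathfrak Y_1(A,P)$. Its domain and its range contain all pairs with first coordinate $\le q$. Given fewer than $\lambda$ further pairs in either structure, choose $q'$ above $q$ and above their first coordinates. Since $r_q$ is onto, there is a $w'\in Y_1(q')$ with $r_q(w')=w$. Then $f_{q',w'}$ extends $f_{q,w}$ and covers the given pairs. The usual induction shows that these maps preserve all formulas of $L_{\infty\lambda}$. ∎

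We need two sentences about such structures.

The first-order sentence $\mathsf{Thread}$ uses a new unary predicate $W$. It says that each $p\in P$ has exactly one $y\in W$ with $J(y,p)$, and that for $p\le p'$ the corresponding elements $y,y'$ satisfy $R(y',y)$.

The sentence $\mathsf{Odd}$ uses new $(n+1)$-ary symbols $B_n$ for $n\ge1$. Write $[y]$ for the set of sequences $(q_1,\dots,q_n)$, of any length, with $B_n(y,q_1,\dots,q_n)$. The sentence says:

- $\le$ is a directed preorder with field $P$;
- if $J(y,p)$, then $p\in P$ and $[y]\in Y_1(p)$;
- if $J(y,p)$, $J(y',p')$, $p\le p'$ and $R(y',y)$, then $[y]=r_p([y'])$.

It belongs to $L_{\omega_1\omega}$, since a finite set of finite sequences can be listed by finitely many variables, in one of countably many patterns. The structure $\mathfrak Y_0(A,P)$ expands to a model of $\mathsf{Thread}$, and $\mathfrak Y_1(A,P)$ expands to a model of $\mathsf{Odd}$. By Lemma 3.1(2), $P$ has a countable cofinal subset in every model of $\mathsf{Odd}\wedge\mathsf{Thread}$.

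**Lemma 3.2** (Countable cofinality). *Let $\mathcal L$ be an intermediate logic with interpolation. Suppose that $\chi\in\mathcal L$ has a model $M$ in which $\le$ is a $\kappa$-directed preorder with field $P$. Then $\chi$ has a model in which $P$ has a countable cofinal subset.*

*Proof.* Suppose not. Take a unary predicate $D$ and the symbols $J,R,W,B_n$ to be new. Then
$$\chi^D\wedge\forall x(Px\to Dx)\wedge\mathsf{Odd}\ \models\ \neg\mathsf{Thread}.$$
An interpolant mentions only $P,\le,J,R$. It is true in $\mathfrak Y_1(M,P)$, which expands to a model of the left side with $D=M$. It is false in $\mathfrak Y_0(M,P)$, which expands to a model of $\mathsf{Thread}$. Since it belongs to $L_{\kappa^+\kappa}$, this contradicts Lemma 3.1(3). ∎

### 3.2. The Lindström theorem

We can now carry out the coding of [1, Lemma 2.2]. The partial maps to be named are the rich samples, and the index of a sample is its description.

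**Lemma 3.3** (Joint Löwenheim–Skolem property). *Let $\mathcal L$ be an intermediate logic with interpolation, let $\varphi\in\mathcal L$, and let $\theta\in\mathrm{CI}_\kappa$. If $\varphi\wedge\theta$ has a model, then it has one of size at most $\kappa$.*

*Proof.* Let $M\models\varphi\wedge\theta$, and give $M$ the trivial chain. Apply Section 2.2 with $\sigma=\theta$, and with $\rho$ the vocabulary of $\varphi\wedge\theta$. We build a structure with three disjoint parts:

- $U$ carries the structure $M$;
- $F$ consists of the rich samples in $M$, and a predicate $F_d$ marks those with description $d$;
- $P$ consists of all maps $\kappa\to M$, with $p\le q$ iff the range of $p$ is contained in that of $q$.

For $\alpha<\kappa$, a partial function $\pi_\alpha$ sends each member of $F\cup P$ to its $\alpha$-th *entry*, if it has one. Note that $P$ is $\kappa$-directed.

**Claim.** The following properties hold in this structure, and their conjunction is expressed by a sentence $\chi\in\mathcal L$.

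1. $F_d$ is non-empty for some $\theta$-description $d$ of level $0$.
2. If $f\in F_d$ and $d$ has level $n$, then the entries $\pi_\alpha f$ for $\alpha<\kappa_n$ exist, lie in $U$, and satisfy the atomic and negated atomic facts recorded in $d$.
3. If $f\in F_d$, $d$ has level $n$, and $p_0,\dots,p_n\in P$, then there are a $\theta$-description $d'\supseteq d$ of level $n+1$ and an $f'\in F_{d'}$ such that
$$\bigwedge_{\alpha<\kappa_n}\pi_\alpha f'=\pi_\alpha f\ \ \wedge\ \bigwedge_{j\le n}\ \bigwedge_{\alpha<\kappa_n}\ \bigvee_{\beta<\kappa_{n+1}}\pi_\beta f'=\pi_\alpha p_j.$$
4. Every element of $U$ is an entry of some $p\in P$. If $p\le q$, then every entry of $p$ is an entry of $q$.
5. The substructure on $U$ satisfies $\varphi$.

*Proof of claim.* Property (3) follows from Lemma 2.3, and the others are immediate. There are at most $\kappa$ descriptions, and each of (1)–(4) quantifies over finitely many points at a time. So these four are expressible in $L_{\kappa^+\omega}$. Property (5) is expressed by $\varphi^U$. ∎

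By Lemma 3.2, $\chi$ has a model in which $P$ has a cofinal subset $\{p_j:j<\omega\}$. In that model, use (1) and (3) to choose descriptions $d_0\subseteq d_1\subseteq\cdots$ and points $f_n\in F_{d_n}$, applying (3) to $p_0,\dots,p_n$ at step $n$. Then $\alpha\mapsto\pi_\alpha f_n$, for any $n$ with $\alpha<\kappa_n$, is a well-defined map from $\kappa$ to $U$. By (3) and (4) it is onto.

By (2), the $\rho$-structure on $U$ is therefore isomorphic to the structure $N$ that Lemma 2.4 associates with $\bigcup_n d_n$. So it satisfies $\theta$ under some chain. Since $\theta$ is chain-independent, it satisfies $\theta$. It also satisfies $\varphi$, and its size is at most $\kappa$. ∎

It remains to compare logics on structures of size at most $\kappa$.

**Lemma 3.4.** *Let $\mathcal L$ and $\mathcal L'$ be intermediate logics with interpolation. Every $\varphi\in\mathcal L$ agrees with some sentence of $\mathcal L'$ on all structures of size at most $\kappa$.*

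*Proof.* Let $\tau$ be the vocabulary of $\varphi$. Take constants $c_\alpha$ for $\alpha<\kappa$. For each atomic $\tau$-sentence $a$ in these constants, including equalities, take a nullary symbol $Z_a$. Let $\delta\in L_{\kappa^+\omega}$ say that the constants enumerate a new predicate $U$, and that $Z_a\leftrightarrow a$ for all $a$. Let primes indicate that all symbols other than the $Z_a$ have been replaced by fresh copies.

In a model of $\delta\wedge\delta'$, the structures on $U$ and $U'$ have the same diagram, so they are isomorphic. Hence
$$\delta\wedge\varphi^U\ \models\ \delta'\to(\varphi^U)'.$$
Let $\gamma\in\mathcal L$ be an interpolant. Its only relation symbols are among the $Z_a$.

On structures with domain $\kappa$, the sentence $\gamma$ is equivalent to a quantifier-free sentence $\beta\in L_{\kappa^+\omega}$ in the $Z_a$. To see this, construct such a sentence for each subformula of $\gamma$ and each assignment $s$ into $\kappa$, by induction. Only the quantifier step needs attention. The complement of a small subset of $\kappa$ has size $\kappa$. So two extensions of $s$ with the same pattern of equalities differ by a permutation of $\kappa$, which is an automorphism. As $\kappa$ is a strong limit, there are fewer than $\kappa$ patterns. The quantifier can thus be replaced by a disjunction with one disjunct for each pattern.

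Let $\beta(c)$ result from substituting $a$ for each $Z_a$ in $\beta$. Let $\varepsilon(c)$ say that the constants enumerate the whole domain. Any $\tau$-structure enumerated by the constants can be placed, as both $U$ and $U'$, inside a model of $\delta\wedge\delta'$ with domain $\kappa$. It follows that $\varepsilon(c)\models\varphi\leftrightarrow\beta(c)$. Consequently, for a second family of constants $c^*$,
$$\varepsilon(c)\wedge\beta(c)\ \models\ \varepsilon(c^*)\to\beta(c^*).$$
Both sides belong to $L_{\kappa^+\omega}$, so there is an interpolant in $\mathcal L'$. It is a $\tau$-sentence, and it agrees with $\varphi$ on every structure that the constants can enumerate. ∎

**Theorem 3.5** (Lindström theorem for $\mathrm{CI}_\kappa$). *An intermediate logic has interpolation iff it is equivalent to $\mathrm{CI}_\kappa$.*

*Proof.* One direction is Theorem 2.6. For the other, let $\mathcal L$ be an intermediate logic with interpolation. By Lemma 3.4, each sentence of $\mathcal L$ agrees with a sentence of $\mathrm{CI}_\kappa$ on structures of size at most $\kappa$, and conversely. Suppose that $\varphi\in\mathcal L$ and $\theta\in\mathrm{CI}_\kappa$ agree on those structures. Then neither $\varphi\wedge\neg\theta$ nor $\neg\varphi\wedge\theta$ has a model of size at most $\kappa$. By Lemma 3.3, neither has a model at all. So $\varphi$ and $\theta$ are equivalent. ∎

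### 3.3. Application: the upward Löwenheim–Skolem property

In this section, $\kappa=\beth_\kappa$ has arbitrary cofinality. A logic has the *upward Löwenheim–Skolem property at $\kappa$* if every sentence with a model of size at least $\kappa$ has arbitrarily large models. The logic $\bigcup_{\lambda<\kappa}L_{\lambda^+\omega}$ has this property. Shelah observes that $L^1_\kappa$ loses it, and asks whether another logic in the same interval can combine it with interpolation [11, Question 1.7].

Recall that the *$\omega_1$-Erdős cardinal*, if it exists, is the least $\eta$ such that every $2$-colouring of the finite subsets of $\eta$ has an uncountable homogeneous set. Here a set is homogeneous if its finite subsets of equal size have equal colour.

**Theorem 3.6.** *Suppose that the $\omega_1$-Erdős cardinal $\eta$ exists, and let $\kappa=\beth_\kappa<\eta$. Let $\mathcal L$ be closed under negation and conjunction, with*
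$$\bigcup_{\lambda<\kappa}L_{\lambda^+\omega}\ \subseteq\ \mathcal L\ \subseteq\ \bigcup_{\lambda<\kappa}L_{\lambda^+\lambda^+}.$$
*If $\mathcal L$ has interpolation, then it lacks the upward Löwenheim–Skolem property at $\kappa$.*

*Proof.* Let $\mathsf{Wide}\in L_{\omega_2\omega}$ say that new constants $c_\alpha$, for $\alpha<\omega_1$, lie in $P$ and satisfy
$$\forall p\ \bigvee_{\beta<\omega_1}\ \bigwedge_{\beta\le\alpha<\omega_1}c_\alpha\not\le p.$$
This rules out a countable cofinal subset, so $\mathsf{Odd}\wedge\mathsf{Wide}\models\neg\mathsf{Thread}$. Let $\gamma\in\mathcal L$ be an interpolant, say $\gamma\in L_{\lambda^+\lambda^+}$ with $\omega_1\le\lambda<\kappa$. We note two consequences.

(i) If $P$ is $\lambda^+$-directed, then $\mathfrak Y_1(A,P)\models\neg\gamma$. Indeed, $\gamma$ fails in $\mathfrak Y_0(A,P)$, and Lemma 3.1(3) applies.

(ii) In a model of $\mathsf{Odd}\wedge\neg\gamma$, every $\omega_1$-sequence from $P$ has an uncountable subsequence with an upper bound. Otherwise the model would expand to a model of $\mathsf{Wide}$.

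Let $\chi$ be the conjunction of $\mathsf{Odd}\wedge\neg\gamma$ with the following statements.

1. Symmetric relations $S_n$ define a $2$-colouring of the finite subsets of a predicate $U$.
2. Each $p\in P$ has entries $\pi_\alpha p\in U$ for $\alpha<\lambda$, and is determined by this sequence.
3. Every element of $U$ is an entry of some $p\in P$. If $p\le q$, then every entry of $p$ is an entry of $q$.
4. No $p\in P$ has an uncountable homogeneous set among its entries.
5. Every element $y$ outside $U\cup P$ satisfies $J(y,p)$ for some $p$, and is determined by $p$ and $[y]$.

Statement (4) needs one conjunct for each map $\omega_1\to\lambda$, and $\lambda^{\omega_1}<\kappa$. So $\chi\in\mathcal L$.

Since $\kappa<\eta$, there is a colouring on $U=\kappa$ with no uncountable homogeneous set. Let $P$ consist of all maps $\lambda\to U$, preordered by inclusion of ranges. It is $\lambda^+$-directed. By (i), $\mathfrak Y_1(U\sqcup P,P)$ expands to a model of $\chi$, of size at least $\kappa$.

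Now take any model of $\chi$, and suppose that $U$ contains a homogeneous set of distinct elements $a_\alpha$, for $\alpha<\omega_1$. Choose $p_\alpha\in P$ having $a_\alpha$ as an entry. By (ii), uncountably many $p_\alpha$ lie below a single $p$. This contradicts (3) and (4). Hence $|U|<\eta$, and by (2) and (5) the whole model has size at most $\eta^\lambda$. ∎

So if such a cardinal exists, Shelah's question has a negative answer already at the first fixed point of the beth function.

## 4. Discussion

We close with three questions that our arguments do not answer.

### 4.1. Other intervals

The Problem has no positive analogue at an uncountable regular cardinal $\lambda$. The order $(\lambda,\le)$ is $\lambda$-directed and is characterized by a sentence of $L_{\lambda^+\omega}$. The proof of Lemma 3.2 therefore shows that no logic between $L_{\lambda^+\omega}$ and $L_{\infty\lambda}$ has interpolation.

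At our singular $\kappa$, the Problem is stated in [4] with the larger upper bound $L_{\kappa^+\kappa^+}$. Theorem 2.6 solves that version as well. The uniqueness proof does not carry over, because Lemma 3.4 counts the equality patterns of a quantifier block.

**Question 4.1.** Is there a logic with interpolation between $L_{\kappa^+\omega}$ and $L_{\kappa^+\kappa^+}$ that is not equivalent to $\mathrm{CI}_\kappa$?

### 4.2. From invariance to syntax

The fragments in [1] come with formation rules, and are then characterized by invariance. Our fragment is defined by invariance. The proof of Theorem 2.6, applied to $\varphi\models\varphi$, puts each of its sentences in a normal form: a countable disjunction of well-founded game sentences. But the conditions linking successive disjuncts are still semantic.

**Question 4.2.** Are there natural formation rules that generate $\mathrm{CI}_\kappa$ up to equivalence?

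### 4.3. Upward transfer without large cardinals

In Theorem 3.6, properties (i) and (ii) are proved in ZFC. The Erdős cardinal serves only to turn them into a bound on the size of models.

**Question 4.3.** Does the conclusion of Theorem 3.6 hold in ZFC for the least $\kappa=\beth_\kappa$?
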